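\documentclass{amsart}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Characterization of parabolic rectifiability in terms of densities}
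\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Preiss's density theorem in parabolic space, in every dimension and codimension. Give $\R^n\times\R$ the metric induced by $(|x|^p+|t|^{p/2})^{1/p}$, where $1\le p<\infty$. Then a nonzero Radon measure has a positive and finite $s$-density almost everywhere if and only if $s$ is an integer and the measure is $s$-rectifiable, meaning that it is absolutely continuous with respect to parabolic Hausdorff measure and is carried by parabolic Lipschitz graphs with arbitrarily small constants. Merlo, Mourgoglou and Puliatti proved this in codimension one for $p=4$, and showed that it fails for $p=\infty$.

Our proof needs no classification or rigidity of non-flat uniform measures. It rests on a sharp lower bound for the projection of an almost uniform measure, which we derive from a quadrature rule with positive weights. On a single time slice it gives a new and short proof of Preiss's Euclidean theorem.
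\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The existence of densities is the oldest criterion for rectifiability. Its hypothesis involves only the masses of small balls and mentions no plane. Besicovitch \cite{Bes38} showed that it suffices for planar sets of finite length. Marstrand \cite{Mar64} proved that a nonzero measure in $\R^n$ can have a positive and finite $s$-density almost everywhere only if $s$ is an integer, and Preiss \cite{Pre87} proved that the measure is then rectifiable. The blow-ups of such a measure are \emph{uniform measures}, and these need not be flat \cite{KP87}. The heart of Preiss's proof is a long analysis of their moments, based on the inner product, which shows that a uniform measure that is nearly flat at infinity is flat; see \cite{DL08} for an exposition.

\vspace{.1cm}

In space-time with the dilations $(x,t)\mapsto(rx,r^2t)$ there are two notions of rectifiability. One uses \emph{regular} Lip(1,1/2) graphs. It is the notion suited to the heat equation, and its quantitative form goes back to Hofmann, Lewis and Nystr\"om \cite{HLN03}. Bortz, Gurung, Hidalgo-Palencia and Hyde \cite{BGHH26} have recently characterized it in codimension one by the finiteness of Jones' square function, extending \cite{AT15,Tol15a}, and Koirala \cite{Koi26} has announced this in all dimensions. The other notion, introduced by Mattila \cite{Mat22}, uses parabolic Lipschitz graphs with small constants and is equivalent to the existence of approximate tangent planes. It is this second notion that densities may be expected to detect.

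\vspace{.1cm}

So far, the parabolic density problem has been studied mainly for the Kor\'anyi norm $(|x|^4+t^2)^{1/4}$, whose fourth power is a polynomial. For this norm, Chousionis and Tyson \cite{CT15} proved Marstrand's theorem. Merlo, Mourgoglou and Puliatti \cite{MMP26} proved Preiss's theorem in codimension one, building on Merlo's work in the Heisenberg groups \cite{Mer22,Mer23}. Apart from the low-dimensional cases related to \cite{CMT20}, we know of no such result in higher codimension. Mattila's recent survey \cite[Section~2 and Theorem~3.6]{Mat26} records the density criterion in codimension one only, and singles it out as the one statement that may depend on the choice of metric. We prove it here in all dimensions, for a scale of metrics that contains the usual ones.

\subsection{Main result}

Fix $n\ge1$ and $1\le p<\infty$, and let $B(X,r)$ be the closed balls of the metric $\|X-Y\|$, where
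\[
\|(x,t)\|:=\big(|x|^p+|t|^{p/2}\big)^{1/p},\qquad (x,t)\in\R^n\times\R .
\]
The lower and upper $s$-densities of a Radon measure $\mu$ are
\[
\Theta^s_*(\mu,X):=\liminf_{r\to0}\frac{\mu(B(X,r))}{r^s},\qquad
\Theta^{s,*}(\mu,X):=\limsup_{r\to0}\frac{\mu(B(X,r))}{r^s}.
\]
Lipschitz $m$-graphs, over horizontal or vertical planes of homogeneous dimension $m$, are defined in Section~\ref{sec:setting}. We write $\calH^s$ for the parabolic Hausdorff measure.

\begin{thm}[Existence of densities is equivalent to rectifiability]\label{thm:main}
Let $s>0$ and let $\mu$ be a nonzero Radon measure on $\R^n\times\R$. Then
\begin{equation}\label{e:density}
0<\Theta^s_*(\mu,X)=\Theta^{s,*}(\mu,X)<\infty\qquad\text{for $\mu$-a.e. $X$}
\end{equation}
if and only if $s$ is an integer and $\mu$ is $s$-rectifiable, that is, $\mu\ll\calH^s$ and for every $\delta>0$ there are countably many $\delta$-Lipschitz $s$-graphs $\Gamma_j$ such that
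\[
\mu\Big((\R^n\times\R)\setminus\bigcup_j\Gamma_j\Big)=0.
\]
\end{thm}

For $\mu=\calH^s\lfloor A$, this is the LG rectifiability of $A$ in the sense of \cite{Mat22,Mat26}. We deduce the hard implication from a local and quantitative statement.

\begin{thm}[Almost uniform measures charge Lipschitz graphs]\label{thm:local}
For all $s,\delta>0$ there are $\ve,c\in(0,1)$, depending only on $n,p,s,\delta$, with the following property. Let $\mu$ be a Radon measure and let $E\subset B(0,1)$ be a compact set with $0\in E$ and $\mu(B(0,1)\setminus E)\le\ve$. Suppose that
\[
|\mu(B(X,r))-r^s|\le\ve r^s\qquad\text{for all $X\in E$ and $0<r\le1$.}
\]
Then $s$ is an integer, and $E$ contains a Borel $\delta$-Lipschitz $s$-graph $\Gamma$ with $\mu(\Gamma)\ge c$.
\end{thm}

In particular, every uniform measure has big pieces of Lipschitz graphs with arbitrarily small constants; the Euclidean counterpart of this is due to Tolsa \cite{Tol15b}. As in \cite{Pre87}, it is also enough that the two densities be close to each other.

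\begin{cor}[Densities with small oscillation]\label{cor:ratio}
For all $s,\delta>0$ there is $\omega=\omega(n,p,s,\delta)>1$ such that the following holds. If $\mu\neq0$ is a Radon measure with $0<\Theta^{s,*}(\mu,\cdot)\le\omega\,\Theta^s_*(\mu,\cdot)<\infty$ $\mu$-a.e., then $s$ is an integer and $\mu$ is carried by countably many $\delta$-Lipschitz $s$-graphs.
\end{cor}

\begin{rem}[The choice of metric]
The case $p=1$ is the norm of \cite{BGHH26}, $p=2$ is the norm of \cite{Mat26}, and $p=4$ is the Kor\'anyi norm. Rectifiability does not depend on $p$, so \eqref{e:density} holds for one $p\in[1,\infty)$ if and only if it holds for all of them. For $p=\infty$ the theorem is false \cite{MMP26}. The reason is that, for the norm $\max\{|x|,|t|^{1/2}\}$, the graph $x=g(t)$ of any function with $|g(t)-g(\tau)|\le|t-\tau|^{1/2}$ carries a uniform measure.
\end{rem}

\begin{rem}[Regular graphs]
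The graphs in Theorem~\ref{thm:main} cannot be taken regular, because there are rectifiable sets of positive measure that meet every regular graph in a null set \cite[Example~8.2]{Mat22}. Thus densities characterize the weaker of the two notions of parabolic rectifiability, and Jones' square function characterizes the stronger.
\end{rem}

\begin{rem}[The Euclidean case]
For measures on $\R^n\times\{0\}$, Theorem~\ref{thm:main} and Corollary~\ref{cor:ratio} are the theorems of Marstrand and Preiss, which we do not use. Our argument bypasses Preiss's rigidity theorem for uniform measures, and it does not prove a parabolic version of that theorem.
\end{rem}

\subsection{Sketch of the proof and organization of the article}

Section~\ref{sec:prelim} contains the notation and four elementary tools. The rest of the article treats the two implications in turn.\\

\noindent\textbf{First implication.} In Section~\ref{sec:flat} we show that every uniform measure has a flat rescaling in the limit. This follows Marstrand's touching argument \cite{M95}, with a separate argument for the time direction. Consequently, a measure satisfying \eqref{e:density} is close to a plane $\V$ at \emph{some} locations and scales. The usual next step is to show that it then stays flat at \emph{all} smaller scales. We show instead that it stays flat at most points, by counting mass.

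In Section~\ref{sec:mainlemma} we project the measure onto $\V$, as in the work of Marstrand and Mattila \cite{Mar61,Mat75}, and we stop, as in the corona constructions of David and Semmes \cite{DS93}, as soon as the support departs from the direction of $\V$. Projection shortens distances. So, at points of the projected support, the smoothed density of the projected measure is at least $1$, and it is strictly larger near a stopping cube. At the top scale this density is nearly $1$. We would like to conclude, by averaging, that the stopping cubes are few.

The difficulty is that we know nothing about the measure inside the stopping cubes. Its projection may have holes there, and the volume of the holes is much larger than the gain. We get around this by replacing Lebesgue measure on $\V$ by a positive measure that lives on the projected support and has the same moments up to high order on each stopping cube. Positivity preserves the gain, and the moment conditions make the cost of the holes smaller than the gain. This is Proposition~\ref{p:key}, the main new estimate. Positive quadrature rules on scattered nodes are well known in approximation theory; see for instance \cite{MNW01}. The implication is completed in Section~\ref{sec:proof}.\\

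\noindent\textbf{Second implication.} That rectifiable measures have densities follows from Lebesgue's differentiation theorem. We include the short proof in Section~\ref{sec:converse}.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Unless we say otherwise, $C$ depends only on $n$, $p$ and $s$.

\subsection{Parabolic setting}\label{sec:setting}

\begin{itemize}
\item (Dilations) We set $D_r(x,t):=(rx,r^2t)$ and $\mu_{X,r}(A):=r^{-s}\mu(X+D_rA)$.

\item (Planes) Let $V\subset\R^n$ be a linear subspace of dimension $k$. We call $V\times\{0\}$ a \emph{horizontal plane}, of homogeneous dimension $m=k$, and $V\times\R$ a \emph{vertical plane}, of homogeneous dimension $m=k+2$. A \emph{plane} is a subspace $\V$ of either kind. We write $B'(z,r):=\V\cap B(z,r)$ for $z\in\V$. Lebesgue measure $\lambda=\lambda_\V$ on $\V$ is normalized by $\lambda(B'(z,r))=r^m$.

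\item (Projections) Given $\V$, we write $X=X'+X''$, where $X'=\pi(X)$ is the orthogonal projection of $X$ onto $\V$. Then $\|X'\|\le\|X\|$ and $\|X''\|\le\|X\|$.

\item (Lipschitz graphs) A set $\Gamma$ is a \emph{$\delta$-Lipschitz $m$-graph} if there is a plane $\V$ of homogeneous dimension $m$ such that $\|X''-Y''\|\le\delta\|X'-Y'\|$ for all $X,Y\in\Gamma$. The closure of such a graph is again one.

\item (Dyadic cubes) The dyadic cubes $Q$ of $\V$ are half-open, with spatial side $\ell(Q)\in2^{\mathbb Z}$ and, if $\V$ is vertical, time side $\ell(Q)^2$. We write $z_Q$ for the center, $\widehat Q$ for the parent, and $|Q|:=\lambda(Q)\approx\ell(Q)^m$. Let $d\ge1$ be the diameter of a cube of side $1$, and set $B_Q:=B'(z_Q,10d\,\ell(Q))$. The $\ell(Q)$-neighborhood of $B_Q$ in $\V$ lies in $B_{\widehat Q}$.

\item (Differentiation) The Lebesgue differentiation theorem holds for $\lambda$, and for every Radon measure whose lower and upper $s$-densities are positive and finite almost everywhere \cite[2.8.17, 2.9]{Fed69}.
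\end{itemize}

\subsection{Uniform measures}

\begin{defn}[Uniform measures]
We denote by $\calU^s$ the set of Radon measures $\nu$ such that $0\in\supp\nu$ and $\nu(B(X,r))=r^s$ for all $X\in\supp\nu$ and $r>0$.
\end{defn}

By the layer cake formula, every $\nu\in\calU^s$ satisfies
\begin{equation}\label{e:laplace}
\int e^{-\theta\|Y-X\|^p}\,d\nu(Y)=\Gamma(1+s/p)\,\theta^{-s/p},\qquad X\in\supp\nu,\quad\theta>0.
\end{equation}

\begin{lem}[Limits of almost uniform measures]\label{l:limits}
Let $\mu_i\to\nu$ weakly in an open set $O$. Let $E_i$ be Borel sets with $\mu_i(F\setminus E_i)\to0$ for every compact $F\subset O$. Suppose that $|\mu_i(B(X,r))-r^s|\le\ve_ir^s$ for $X\in E_i$ and $r\le r_i$, where $\ve_i\to0$. Then every $X\in\supp\nu$ is a limit of points $X_i\in E_i$. Moreover, if $X$ is any such limit, then $\nu(B(X,r))=r^s$ whenever $B(X,r)\subset O$ and $r<\liminf r_i$.
\end{lem}

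\begin{proof}
A neighborhood of a point of $\supp\nu$ has $\mu_i$-measure bounded below for large $i$, so it meets $E_i$. If $X_i\to X$ and $h>0$ is small, then $B(X_i,r-h)\subset B(X,r)$ and $B(X,r+h)\subset B(X_i,r+2h)$ for large $i$. Hence $(r-h)^s\le\nu(B(X,r))\le(r+2h)^s$, and we let $h\to0$.
\end{proof}

In particular, $\calU^s$ is weakly compact. The first of our four tools says that an almost uniform measure lying near a plane fills it.

\begin{lem}[No large holes]\label{l:holes}
Let $\V$ have homogeneous dimension $m\ge1$. For each $\kappa>0$ there is $\eta_0\in(0,1)$ such that the following holds. Suppose that $E$ is a Borel set containing $0$, and that
\begin{enumerate}
\item $|\mu(B(X,r))-r^m|\le\eta_0r^m$ for all $X\in E$ and $r\le4d$;
\item $\mu(B(0,4d)\setminus E)\le\eta_0$;
\item $\|X''\|\le\eta_0$ for all $X\in E\cap B(0,4d)$.
\end{enumerate}
Then $\dist(z,\pi(E))\le\kappa/2$ for all $z\in B'(0,2d)$.
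\end{lem}

\begin{proof}
Otherwise there are counterexamples $(\mu_i,E_i,z_i)$ with $\eta_0=1/i$. Along a subsequence, $z_i\to z$ and $\mu_i\to\nu$ in the interior of $B(0,4d)$. By Lemma~\ref{l:limits}, $\supp\nu\subset\V$, and $\nu$ agrees with $\lambda$ on all small balls centered in $\supp\nu$. Differentiation gives $\nu=\lambda\lfloor\supp\nu$. Since also $\nu(B(0,3d))=(3d)^m=\lambda(B'(0,3d))$, we get $B'(0,3d)\subset\supp\nu$. Thus $z$ is a limit of points of $E_i$, a contradiction.
\end{proof}

\subsection{Auxiliary results}\label{sec:aux}

Fix a plane $\V$ with $1\le m\le n+1$, and let $k$ be its spatial dimension.

\begin{notation}[The kernel and its exponents]
We set
\[
K(X):=\frac{e^{-\|X\|^p}}{\Gamma(1+m/p)},\qquad
\gamma:=\begin{cases}p+1&\text{if }k=1,\\ p+2&\text{if }k\ne1,\end{cases}
\]
so that $\int K\,d\lambda=1$. Convolutions are always taken in $\V$. We fix integers $J\ge p+n$ and $L\ge2(2m+\gamma+1)$, and let $\calP$ be the space of polynomials on $\V$ of degree at most $2J$. For $0<\ell\le1$ and $z=(x,t)\in\V$, let
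\[
H_\ell(z):=\ell^p\Big[\Big(1+\frac{|x|}{\ell}\Big)^{p-J-1}+\Big(1+\frac{|t|}{\ell^2}\Big)^{p/2-J-1}\Big](1+\|z\|)^{-L-m-1}.
\]
The first term in the bracket is omitted if $k=0$, and the second is omitted if $\V$ is horizontal.
\end{notation}

The function $H_\ell(z)$ increases with $\ell$, and it changes by a bounded factor when $z$ moves by a distance $O(\ell)$. The two terms have integrals $O(\ell^{p+k})$ and $O(\ell^{p+2})$, even after multiplication by $(1+\|z\|)^L$. Thus
\begin{equation}\label{e:H}
\int H_\ell(z)\,(1+\|z\|)^L\,d\lambda(z)\lesssim\ell^\gamma .
\end{equation}

\begin{lem}[Polynomial approximation of the kernel]\label{l:kernel}
For all $0<\ell\le1$ and $z\in\V$ there is $q\in\calP$ such that $|K-q|\lesssim H_\ell(z)$ on $B'(z,10d\ell)$.
\end{lem}

\begin{proof}
Write $z=(x,t)$ and $N:=L+m+1$. Up to a constant factor, $K$ is the product of $K_1(x)=e^{-|x|^p}$ and $K_2(t)=e^{-|t|^{p/2}}$. If $|x|\le20d\ell$, let $q_1:=1$. Otherwise, let $q_1$ be the Taylor polynomial of $K_1$ of degree $J$ at $x$. Since $|D^{J+1}K_1(y)|\lesssim|y|^{p-J-1}(1+|y|)^{-N}$, in both cases
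\[
|K_1(y)-q_1(y)|\lesssim\ell^p(1+|x|/\ell)^{p-J-1}(1+|x|)^{-N}\qquad\text{for }|y-x|\le10d\ell .
\]
In particular, $|K_1|+|q_1|\lesssim(1+|x|)^{-N}$ there. The same construction, with $\ell^2$ and $p/2$ in place of $\ell$ and $p$, gives a polynomial $q_2$ for $K_2$. We take for $q$ the appropriate multiple of $q_1q_2$, dropping a factor if the corresponding variable is absent.
\end{proof}

\begin{lem}[Quadrature with positive weights]\label{l:quadrature}
There is $\kappa=\kappa(n,p)\in(0,1)$ with the following property. Let $Q$ be a cube in $\V$. Let $a\colon Q\to(0,\infty)$ and $f\colon Q\to\V$ be Borel maps with $\sup a\le8\inf a$ and $\|f(z)-z\|\le2\kappa\,\ell(Q)$ for all $z\in Q$. Then there is a continuous $u\colon Q\to[\frac12,\frac32]$ such that
\[
\int_Q(q\circ f)\,u\,a\,d\lambda=\int_Qq\,a\,d\lambda\qquad\text{for all }q\in\calP .
\]
\end{lem}

\begin{proof}
We may assume that $Q$ is the unit cube and $1\le a\le8$. On the finite-dimensional space $\calP$, the bilinear form $A(P,q):=\int_QP\,(q\circ f)\,a\,d\lambda$ differs by $O(\kappa)$ from the form $\int_QP\,q\,a\,d\lambda$, which is uniformly positive definite. The linear functional $q\mapsto\int_Q(q-q\circ f)\,a\,d\lambda$ has norm $O(\kappa)$. For small $\kappa$ it therefore equals $A(P,\cdot)$ for some $P\in\calP$ with $\sup_Q|P|\lesssim\kappa$. Take $u:=1+P$.
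\end{proof}

The last tool writes a slowly varying weight, up to a very small error, as the convolution of $K$ with a positive function.

\begin{lem}[Approximate inversion of the kernel]\label{l:inversion}
Let $\chi_0\colon\V\to[0,1]$ be supported in $B'(0,1/8)$, with $\|\chi_0\|_{C^L}\le C_0$, and let $w:=(\chi_0\circ D_{1/R})^L$. If $R$ is large in terms of $n,p,C_0$, there is a continuous function $a>0$ on $\V$ with the following properties, where the constants may depend on $C_0$.
\begin{enumerate}
\item $w/2\le a\le4$, and $a=R^{-L/2}$ outside $B'(0,R/8)$.
\item $a(z)\le8a(\xi)$ if $\|z-\xi\|\le1$, and $a(z)\lesssim a(\xi)(1+\|z-\xi\|)^L$ for all $z,\xi\in\V$.
\item $K*a\le w+CR^{-L/2}$.
\item $\int_\Omega a\,d\lambda\ge\int w\,d\lambda$ for every bounded Borel set $\Omega$ with $B'(0,R/8)\subset\Omega\subset\V$.
\end{enumerate}
\end{lem}

\begin{proof}
On polynomials of degree less than $L$, convolution with $K$ acts as the identity plus a nilpotent differential operator with constant coefficients. So it has an inverse of the form $\mathcal L=\sum_{|\alpha|<L}c_\alpha\partial^\alpha$, with $c_0=1$. Put $\chi:=\chi_0\circ D_{1/R}$, $v:=w+R^{-L/2}$ and $a:=\mathcal Lv$. For $1\le|\alpha|\le L$,
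\[
|\partial^\alpha v|\lesssim R^{-|\alpha|}\chi^{L-|\alpha|}\le R^{-1/2}\,(R^{-1/2})^{|\alpha|}\chi^{L-|\alpha|}\le R^{-1/2}v .
\]
Hence, for large $R$, we have $v/2\le a\le2v$, and $v(z)\le2v(\xi)$ when $\|z-\xi\|\le1$. Together with $|\chi(z)-\chi(\xi)|\lesssim\|z-\xi\|/R$, this gives (1) and (2).

Let $q$ be the Taylor polynomial of $v$ of degree $L-1$ at $z$. Then $K*a(z)-v(z)=K*\mathcal L(v-q)(z)$. This is $O(R^{-L})$, because the derivatives of $v$ of order $L$ are $O(R^{-L})$ and $K$ has finite moments of all orders. This proves (3). Finally, (4) holds because $\int\partial^\alpha w\,d\lambda=0$ for $\alpha\ne0$.
\end{proof}

\section{Flat blow-ups of uniform measures}\label{sec:flat}

\begin{prop}[Every uniform measure is flat somewhere]\label{p:flat}
Let $s>0$ and $\nu_0\in\calU^s$. Then $s$ is an integer. Moreover, there are a plane $\V$ of homogeneous dimension $s$, points $Y_l\in\supp\nu_0$ and radii $r_l>0$ such that $(\nu_0)_{Y_l,r_l}\to\lambda_\V$ weakly.
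\end{prop}

\begin{proof}
Let $\calC\subset\calU^s$ be the weak closure of $\{(\nu_0)_{Y,r}:Y\in\supp\nu_0,\ r>0\}$. By Lemma~\ref{l:limits}, $\calC$ is compact, and $\nu_{X,r}\in\calC$ whenever $\nu\in\calC$ and $X\in\supp\nu$. So $\calC$ contains all \emph{blow-ups} of its elements, that is, all limits of $\nu_{X,r}$ along sequences $r\to0$, with $X\in\supp\nu$ fixed.

Choose a plane $\V$ of least linear dimension that contains the support of some element of $\calC$. Let $V$ be its spatial part and $k:=\dim V$, and let $\calC_\V$ be the set of elements of $\calC$ supported in $\V$. We observe that
\begin{equation}\label{e:null}
\text{no $\nu\in\calC_\V$ charges a translate of a plane strictly contained in $\V$.}
\end{equation}
Indeed, a blow-up at a density point of such a translate would be supported in the smaller plane.

\medskip
\noindent\textbf{Step 1: no $\nu\in\calC_\V$ is supported in a half-space $\{x\cdot e\ge0\}$ with $e\in V\setminus\{0\}$.} We may assume $k\ge1$. Let $F(X):=\int e^{-\|Y-X\|^p}d\nu(Y)$ for $X=(x,t)\in\V$. By \eqref{e:null}, $\nu$-a.e. $Y=(y,\tau)$ has $y\ne0$, and also $\tau\ne0$ if $\V$ is vertical. At such points the restriction of $e^{-\|\cdot\|^p}$ to $\V$ is smooth. The function $e^{-\|\cdot\|^p}$ is also Lipschitz in the parabolic metric, with rapidly decaying local constants. Dominated convergence therefore gives
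\[
F(X)=F(0)+b\cdot x+o(\|X\|),\qquad b:=p\int|y|^{p-2}y\,e^{-\|Y\|^p}d\nu(Y)\in V .
\]
By \eqref{e:laplace}, $F$ is constant on $\supp\nu$. So the blow-ups of $\nu$ at $0$ are supported in $\V\cap\{b\cdot x=0\}$, and the minimality of $\V$ forces $b=0$. If $\nu$ were supported in $\{x\cdot e\ge0\}$, the identity $b\cdot e=0$ would put its support in $\{x\cdot e=0\}$, contrary to \eqref{e:null}.

\medskip
\noindent\textbf{Step 2: every $\nu\in\calC_\V$ has support $V\times T$ for some closed $T\subset\R$.} Otherwise there are $x_0,x_1\in V$ and $t_0$ with $(x_1,t_0)\in\supp\nu$ and $(x_0,t_0)\notin\supp\nu$. Choose $h>0$ such that $(x_0,t)\notin\supp\nu$ for $|t-t_0|\le h$, and then $M$ such that $Mh^2>|x_1-x_0|^2$. Let $X_*=(x_*,t_*)$ minimize $|x-x_0|^2+M(t-t_0)^2$ on $\supp\nu$. Then $|t_*-t_0|<h$, so $e:=x_*-x_0\ne0$. By minimality, $(x-x_*)\cdot e\ge-O(\|X-X_*\|^2)$ for $X\in\supp\nu$ near $X_*$. The blow-ups of $\nu$ at $X_*$ then contradict Step~1.

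\medskip
\noindent\textbf{Step 3: if $\V$ is vertical, then $T=\R$.} Fix a nonnegative $\varphi\in C_c(V)$ with $\int\varphi=1$, and define measures on $T$ by
\[
\vartheta_R(A):=R^{-k}\int_{V\times A}\varphi(y/R)\,d\nu(y,\tau),\qquad R\ge1 .
\]
If $k=0$, these all equal $\nu$. Unit balls have $\nu$-measure $O(1)$, so $\vartheta_R([-u,u])\lesssim_\varphi1+u$. Let $\vartheta$ be a weak limit of $\vartheta_R$ along a sequence $R\to\infty$. For fixed $\theta>0$ we have, uniformly in $y\in V$,
\[
\int_V\varphi(x/R)\,e^{-\theta|x-y|^p}dx=c_k\,\theta^{-k/p}\varphi(y/R)+o(1)\,(1+|y|/R)^{-k-1}.
\]
By Step~2, \eqref{e:laplace} holds at $X=(x,t)$ for all $x\in V$ and $t\in T$. We multiply it by $R^{-k}\varphi(x/R)$, integrate in $x$, and pass to the limit. The result is
\[
\int e^{-\theta|t-\tau|^{p/2}}d\vartheta(\tau)=c\,\theta^{-(s-k)/p},\qquad t\in T,\quad\theta>0,
\]
with $c>0$. The left side is nonincreasing in $\theta$, so $\alpha:=(s-k)/2\ge0$. By the uniqueness of the Laplace transform, there is $c'>0$ such that
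\begin{equation}\label{e:line}
\vartheta([t-u,t+u])=c'u^\alpha,\qquad t\in T,\quad u>0 .
\end{equation}

If $\alpha=0$, then $\supp\vartheta=\{t\}$ for every $t\in T$. So $T=\{0\}$, contrary to \eqref{e:null}. Thus $\alpha>0$. Suppose that $T\ne\R$. After a reflection, there are $t_1\in T$ and $h>0$ with $T\cap(t_1-h,t_1)=\varnothing$. Then \eqref{e:line} gives $\vartheta([t_1,t_1+u])=c'u^\alpha$ for $u<h$. Hence $\vartheta$ has the density $c'\alpha(t-t_1)^{\alpha-1}$ on $(t_1,t_1+h)$, and this interval lies in $T$. Applying \eqref{e:line} at a point $t$ of the interval, we find that $u^{\alpha-1}\to2\alpha(t-t_1)^{\alpha-1}$ as $u\to0$. This forces $\alpha=1$ and then $1=2$, which is absurd.

\medskip
We have shown that $\supp\nu=\V$ for every $\nu\in\calC_\V$. A maximal $r$-separated subset of $B'(0,1)$ has $\approx r^{-s}$ points, by the uniformity of $\nu$, and also $\approx r^{-m}$ points, where $m$ is the homogeneous dimension of $\V$. So $s=m$. Then $\nu$ and $\lambda_\V$ agree on all balls centered in $\V$, and hence $\nu=\lambda_\V$.
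\end{proof}

\section{The main lemma for density implies rectifiability}\label{sec:mainlemma}

\begin{thm}[Main Lemma: one flat scale produces a Lipschitz graph]\label{thm:mainlemma}
Let $\V$ be a plane of homogeneous dimension $m\ge1$, and let $\mu_i\to\lambda_\V$ weakly. Suppose that there are compact sets $E_i\subset B(0,10)$ and numbers $\ve_i\to0$ such that $\mu_i(B(0,10)\setminus E_i)\le\ve_i$ and
\begin{equation}\label{e:almost}
|\mu_i(B(X,r))-r^m|\le\ve_ir^m\qquad\text{for all $X\in E_i$ and $0<r\le1$.}
\end{equation}
Then, for every $\delta>0$ and all large $i$, the set $E_i$ contains a Borel $\delta$-Lipschitz graph $\Gamma_i$ over $\V$ with $\mu_i(\Gamma_i)\ge\frac12\,4^{-m}$.
\end{thm}

If $m=n+2$, then $E_i$ is itself a graph, so we assume $m\le n+1$ and use the notation of Section~\ref{sec:aux}.

\begin{notation}[Choice of constants]
We take $\kappa$ from Lemma~\ref{l:quadrature}, then $\eta_0$ from Lemma~\ref{l:holes}, and we set
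\[
\eta:=\min\{\eta_0,\delta\},\qquad\eta_1:=\tfrac14(\eta/8)^m .
\]
Next we fix a large number $R$, depending on $n,p,\eta$, and finally we let $i\to\infty$. In this section implicit constants may depend on $\eta$, but not on $R$ or $i$, and $o(1)$ refers to $i\to\infty$ with $R$ fixed. We drop the index $i$ and always assume that it is large. We also fix a dyadic number $\ell_0\le1/(100d)$, and we put
\[
\sigma:=\pi_\#(\mu\lfloor E),\qquad\zeta:=\pi_\#\big(\mu\lfloor(B(0,10)\setminus E)\big).
\]
\end{notation}

The hypotheses give at once
\begin{equation}\label{e:top}
\zeta(\V)\le\ve,\qquad\sup_{X\in E}\|X''\|=o(1),\qquad\sup_{z\in B'(0,3)}\dist(z,\pi(E))=o(1).
\end{equation}

\subsection{The stopping cubes}

\begin{notation}[Stopping conditions]
Let $Q$ be a dyadic cube of $\V$.
\begin{itemize}
\item $Q$ is \emph{rough} if there are $X,Y\in E$ with $X',Y'\in B_Q$ and $\|X''-Y''\|>\eta\,\ell(Q)$.
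\item $Q$ is \emph{heavy} if $\zeta(B_Q)>\eta_1\ell(Q)^m$.
\end{itemize}
By \eqref{e:top}, all such cubes have side $o(1)$. The \emph{stopping cubes} are the maximal cubes among those that are rough or heavy. A cube is \emph{good} if it is not contained in a stopping cube. Let $\calS$ be the family of stopping cubes that meet $B'(0,2)$, and let $\calR$ be the family of rough cubes in $\calS$. Let $G$ be the set of points of $B'(0,2)$ that lie in no stopping cube.
\end{notation}

The cubes of $\calS\setminus\calR$ are heavy and disjoint. The $5r$-covering lemma, applied to their balls $B_Q$, gives
\begin{equation}\label{e:heavy}
\sum_{Q\in\calS\setminus\calR}|Q|\lesssim\zeta(\V)\le\ve .
\end{equation}

\begin{lem}[Properties of the stopping cubes]\label{l:stopping}
Let $Q$ be a cube with $\ell(Q)<\ell_0$ that meets $B'(0,2)$ and has a good parent. Then:
\begin{enumerate}
\item $\sigma(Q)\lesssim|Q|$.
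\item $\dist(z,\pi(E))\le\kappa\,\ell(Q)$ for all $z\in Q$.
\item If $Q\in\calR$, there is a Borel set $A_Q\subset E\cap\pi^{-1}(B_{\widehat Q})$ such that, for every $W\in\R^n\times\R$,
\[
\mu\big(\{Y\in A_Q:\|W''-Y''\|\ge\eta\,\ell(Q)/4\}\big)\gtrsim|Q| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\widehat Q$ is not rough, $E\cap\pi^{-1}(Q)$ has diameter at most $3d\,\ell(Q)$, and \eqref{e:almost} applies.

(2) Let $P$ be a good cube that meets $B'(0,2)$ and has side $\ell\le\ell_0$. Suppose that there is $X\in E$ with $\dist(X',P)\le\ell$. The ball $B(X,4d\ell)$ lies in $B(0,10)$ and projects into $B_P$, and $P\subset B'(X',2d\ell)$. Since $P$ is neither rough nor heavy, Lemma~\ref{l:holes} applies to $\mu_{X,\ell}$. It shows that every point of $P$ is within $\kappa\ell/2$ of $\pi(E)$. This is (2) for the children of $P$, and it also provides a suitable point $X$ for each of them. The induction starts at side $\ell_0$, by \eqref{e:top}.

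(3) Take $X,Y$ as in the definition of a rough cube, and let $A_Q$ be the part of $E$ in the union of the balls of radius $\eta\ell(Q)/4$ centered at $X$ and $Y$. Both balls project into $B_{\widehat Q}$, and $\widehat Q$ is not heavy. So each of them meets $E$ in a set of measure at least
\[
\tfrac12\big(\eta\ell(Q)/4\big)^m-\eta_1\big(2\ell(Q)\big)^m=\tfrac14\big(\eta\ell(Q)/4\big)^m .
\]
At least one of $X'',Y''$ is at distance greater than $\eta\ell(Q)/2$ from $W''$, and we use the corresponding ball.
\end{proof}

\begin{lem}[The points where we never stop]\label{l:graph}
The set $\Gamma:=E\cap\pi^{-1}(G)$ is an $\eta$-Lipschitz graph with $\pi(\Gamma)=G$. Moreover, $\sigma+\zeta\ge(1-\ve)\lambda$ on $G$.
\end{lem}

\begin{proof}
All cubes that contain a point of $G$ are good. So $G\subset\pi(E)$, by Lemma~\ref{l:stopping}(2) and the compactness of $E$. Let $X,Y\in\Gamma$. If $X'\ne Y'$, take the cube $Q\ni X'$ with $\ell(Q)\le\|X'-Y'\|<2\ell(Q)$. It is not rough, so $\|X''-Y''\|\le\eta\|X'-Y'\|$. If $X'=Y'$, arbitrarily small cubes give $X''=Y''$. Finally, for $X\in\Gamma$ and $r\le1$ we have $(\sigma+\zeta)(B'(X',r))\ge\mu(B(X,r))\ge(1-\ve)r^m$. The last assertion follows by differentiation.
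\end{proof}

It remains to show that the stopping cubes occupy a small part of $B'(0,1/4)$.

\subsection{A partition of unity above the stopping cubes}

We will examine each stopping cube from a much larger scale. Define the $1$-Lipschitz function
\[
\rho(z):=\sup_{Q\in\calS}\big(R^2\ell(Q)-\dist(z,Q)\big)_+,\qquad z\in\V,
\]
with $\rho=0$ if $\calS$ is empty. Then $\sup\rho=o(1)$. The open set $U:=\{\rho>0\}$ contains all cubes of $\calS$.

\begin{notation}[Whitney weights]
Choose a maximal family of points $z_j\in U$ for which the balls $B'(z_j,\rho_j/100)$ are disjoint, where $\rho_j:=\rho(z_j)$. As usual, the balls $B'(z_j,\rho_j/16)$ cover $U$. The balls $B_j:=B'(z_j,3\rho_j/4)$ have bounded overlap, and $\rho\approx\rho_j$ on $B_j$.

Fix a smooth function $\varphi\colon\V\to[0,1]$ that equals $1$ on $B'(0,1/2)$ and is supported in $B'(0,1)$. Set
\[
\varphi_j(z):=\varphi\big(D_{8/\rho_j}(z-z_j)\big),\qquad
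\chi_j:=\varphi\,\varphi_j\Big(\sum_l\varphi_l^L\Big)^{-1/L},\qquad w_j:=\chi_j^L,\qquad r_j:=\rho_j/R .
\]
Then $\sum_jw_j=\varphi^L\mathbf 1_U$. The functions $z\mapsto\chi_j(z_j+D_{\rho_j}z)$ are supported in $B'(0,1/8)$, and their $C^L$ norms are bounded in terms of $n$ and $p$. From now on we keep only those $j$ for which $w_j\not\equiv0$. For these, $B_j\subset B'(0,2)$, and so $\sum_j\rho_j^m\lesssim1$.
\end{notation}

\subsection{A key estimate for the projected measure}

\begin{prop}[The projection gains mass near rough cubes]\label{p:key}
If $R$ is large enough in terms of $n,p,\eta$, then for every $j$,
\begin{multline*}
\int w_j\,d\sigma\ \ge\ \int w_j\,d\lambda+\sum_{Q\in\calR}w_j(z_Q)\Big(\frac{\ell(Q)}{r_j}\Big)^{\gamma}|Q|\\
-C\Big[(\ve+R^{-L/2})\,\rho_j^m+\zeta(B_j)+\sum_{Q\in\calS\setminus\calR,\ Q\subset B_j}|Q|\Big].
\end{multline*}
\end{prop}

\begin{proof}
We translate and dilate so that $z_j=0$ and $r_j=1$. We rescale the measures, the set $E$ and the cubes accordingly, and keep their names. Now $\rho_j=R$, and Lemma~\ref{l:inversion} applies to $w:=w_j$. Let $a$ be the function that it provides.

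Let $\calS_0$ be the family of stopping cubes that meet $B'(0,R/2)$. Since $\rho\le3R/2$ on this ball,
\begin{equation}\label{e:small}
\ell(Q)\le2/R\qquad\text{for all }Q\in\calS_0 .
\end{equation}
In particular, these cubes lie in $B_j$. Let $\calR_0$ be the family of cubes of $\calR$ that meet $B'(0,R/5)$. Let $\Omega$ be the union of $B'(0,R/4)$ and the stopping cubes that meet it. Let $\sigma_0$ and $\zeta_0$ be the restrictions of $\sigma$ and $\zeta$ to $B'(0,R/2)$, and let $E_0:=E\cap\pi^{-1}(B'(0,R/2))$. We set
\[
g:=K*\sigma_0,\qquad\Xi:=\sum_{Q\in\calR_0}a(z_Q)\,\ell(Q)^\gamma|Q|,\qquad
\calE:=(\ve+R^{-L/2})R^m+\zeta_0(\V)+\sum_{Q\in\calS_0\setminus\calR}|Q| .
\]

\medskip
\noindent\textbf{Step 1: passing to the smoothed density.} By \eqref{e:small}, the cubes of side $\approx1$ that meet $B'(0,R/2)$ are good. So Lemma~\ref{l:stopping}(1) gives $\sigma_0(\V)\lesssim R^m$. Since $K$ is even and $a>0$, Lemma~\ref{l:inversion}(3) yields
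\begin{equation}\label{e:step1}
\int_\Omega g\,a\,d\lambda\le\int K*a\,d\sigma_0\le\int w\,d\sigma+C\calE .
\end{equation}

\medskip
\noindent\textbf{Step 2: moving the integration onto $E$.} We define Borel maps $T\colon\Omega\to E$ and $u\colon\Omega\to[\frac12,\frac32]$. For $z\in\Omega\cap G$, let $T(z)$ be the point of $\Gamma$ above $z$, and let $u(z):=1$. Now let $Q\subset\Omega$ be a stopping cube. We split $Q$ into finitely many Borel pieces of diameter at most $\kappa\ell(Q)$. By Lemma~\ref{l:stopping}(2), we can choose $T$ constant on each piece so that
\[
\|T(z)'-z\|\le2\kappa\,\ell(Q),\qquad z\in Q .
\]
Then we let $u$ be given on $Q$ by Lemma~\ref{l:quadrature}, with $f=\pi\circ T$. Taking $q=1$ in that lemma and using Lemma~\ref{l:inversion}(4), we get
\begin{equation}\label{e:total}
\int_\Omega u\,a\,d\lambda=\int_\Omega a\,d\lambda\ge\int w\,d\lambda .
\end{equation}

For $z\in\Omega$ we write
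\[
g(T(z)')=\int_{E_0}K(T(z)-Y)\,d\mu(Y)+e(z),\qquad
e(z):=\int_{E_0}\big[K(T(z)'-Y')-K(T(z)-Y)\big]\,d\mu(Y).
\]
The integrand in $e(z)$ is nonnegative, because $\pi$ decreases norms. The ball $B(T(z),R/8)$ projects into $B'(0,R/2)$, and in the original coordinates it has radius $o(1)$ and lies in $B(0,10)$. By \eqref{e:almost} and the layer cake formula,
\[
\int_{B(T(z),R/8)}K(T(z)-Y)\,d\mu(Y)\ge(1-\ve)\int_{B'(0,R/8)}K\,d\lambda\ge1-\ve-CR^{-L}.
\]
The part of this integral that comes from outside $E$ is at most
\[
\int K(T(z)'-\xi)\,d\zeta_0(\xi)\lesssim\int(1+\|z-\xi\|)^{-m-1}\,d\zeta_0(\xi).
\]
We integrate these bounds against the positive measure $u\,a\,d\lambda$. Using \eqref{e:total}, $u\ge\frac12$, $a\le4$ and $\lambda(\Omega)\lesssim R^m$, we obtain
\begin{equation}\label{e:step2}
\int_\Omega g(T(z)')\,u\,a\,d\lambda\ge\int w\,d\lambda+\frac12\int_\Omega e\,a\,d\lambda-C\calE .
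\end{equation}

\medskip
\noindent\textbf{Step 3: the cost of the holes.} We claim that
\begin{equation}\label{e:step3}
\Big|\int_\Omega g(T(z)')\,u\,a\,d\lambda-\int_\Omega g\,a\,d\lambda\Big|\lesssim\Xi+\calE .
\end{equation}
The two integrands agree on $G$. For a stopping cube $Q\subset\Omega$, the functional
\[
\phi\longmapsto\int_Q\big[\phi(T(z)')\,u(z)-\phi(z)\big]\,a(z)\,d\lambda(z)
\]
vanishes on $\calP$ and is bounded by $Ca(z_Q)|Q|\sup_{B_Q}|\phi|$. We apply it to $\phi=K(\cdot-\xi)$, use Lemma~\ref{l:kernel}, and integrate with respect to $\sigma_0$. This bounds the left side of \eqref{e:step3} by a constant times
\[
\sum_{Q\in\calS_0}a(z_Q)\,|Q|\int H_{\ell(Q)}(z_Q-\xi)\,d\sigma_0(\xi).
\]
Let $\ell(\xi)$ be the side of the stopping cube that contains $\xi$, with $\ell(\xi):=0$ for $\xi\in G$. We split each integral according to the size of $\ell(\xi)$.

Consider first the points with $\ell(\xi)\le\ell(Q)$. A cube $P$ of side $\ell(Q)$ that contains such a point has a good parent, so $\sigma(P)\lesssim|P|$. Since $H_{\ell(Q)}(z_Q-\cdot)$ is comparable to a constant on $P$, \eqref{e:H} gives
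\[
\int_{\{\ell(\xi)\le\ell(Q)\}}H_{\ell(Q)}(z_Q-\xi)\,d\sigma_0(\xi)\lesssim\int H_{\ell(Q)}\,d\lambda\lesssim\ell(Q)^\gamma .
\]
For the remaining points we sum over $Q$ first. Let $\xi\in P\in\calS_0$. The stopping cubes are disjoint and $H_\ell$ increases with $\ell$. So Lemma~\ref{l:inversion}(2) and \eqref{e:H} give
\[
\sum_{\substack{Q\in\calS_0\\ \ell(Q)<\ell(P)}}a(z_Q)\,|Q|\,H_{\ell(Q)}(z_Q-\xi)
\lesssim\int a(z)\,H_{\ell(P)}(z-\xi)\,d\lambda(z)\lesssim a(z_P)\,\ell(P)^\gamma .
\]
We integrate this over $P$, using $\sigma(P)\lesssim|P|$, and sum over $P$. Altogether, the left side of \eqref{e:step3} is at most
\[
C\sum_{Q\in\calS_0}a(z_Q)\,\ell(Q)^\gamma|Q| .
\]
The cubes of $\calR_0$ contribute $C\Xi$, and the cubes that are not rough contribute at most $C\calE$. The other cubes miss $B'(0,R/5)$. They have $a(z_Q)=R^{-L/2}$ and total measure $O(R^m)$, so they also contribute at most $C\calE$. This proves \eqref{e:step3}.

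\medskip
\noindent\textbf{Step 4: the gain.} We claim that
\begin{equation}\label{e:step4}
\int_\Omega e\,a\,d\lambda\gtrsim(\log R)\,\Xi .
\end{equation}
Selecting greedily in order of decreasing size, we find $\calR_1\subset\calR_0$ such that the balls $B_{\widehat Q}$, $Q\in\calR_1$, are disjoint, and every ball $B_{\widehat Q}$ with $Q\in\calR_0$ meets a selected ball that is at least as large. The cubes of $\calR_0$ are disjoint, and $a$ is comparable to a constant on unit balls. Hence
\begin{equation}\label{e:selected}
\Xi\lesssim\sum_{Q\in\calR_1}a(z_Q)\,\ell(Q)^\gamma|Q| .
\end{equation}
The sets $A_Q$, $Q\in\calR_1$, of Lemma~\ref{l:stopping}(3) are disjoint subsets of $E_0$.

Fix $Q\in\calR_1$, and write $\ell:=\ell(Q)$ and $z_Q=(x_Q,t_Q)$. Let $\Omega_Q\subset\Omega$ be the set of $z=(x,t)\in B'(z_Q,1)$ with $|x-x_Q|\ge R^{-1/2}$; the last condition is omitted if $k=0$. Let $z\in\Omega_Q$, and let $Y\in A_Q$ be such that $Z:=T(z)-Y$ satisfies $\|Z''\|\ge\eta\ell/4$. Write $x'$ for the spatial part of $Z'$, and $Z''=(x'',t'')$. By \eqref{e:small}, $Z'$ is within $O(1/R)$ of $z-z_Q$. So $\|Z'\|\le2$, and if $k\ge1$ then $|x'|\approx|x-x_Q|\ge\ell$. We have
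\[
K(Z')-K(Z)\gtrsim\min\big\{1,\|Z\|^p-\|Z'\|^p\big\},\qquad
\|Z\|^p-\|Z'\|^p=\big(|x'|^2+|x''|^2\big)^{p/2}-|x'|^p+|t''|^{p/2}.
\]
Either $|x''|\gtrsim\ell$ or $|t''|\gtrsim\ell^2$. It follows that $K(Z')-K(Z)\gtrsim h_Q(z)$, where
\[
h_Q(z):=\begin{cases}\ell^p&\text{if }k=0,\\ \min\{\ell^p,\ \ell^2|x-x_Q|^{p-2}\}&\text{if }k\ge1 .\end{cases}
\]
By Lemma~\ref{l:stopping}(3) with $W=T(z)$, these points $Y$ form a set of measure $\gtrsim|Q|$. Therefore
\begin{equation}\label{e:e-lower}
e(z)\gtrsim\sum_{Q\in\calR_1}|Q|\,h_Q(z)\,\mathbf 1_{\Omega_Q}(z).
\end{equation}

We now integrate $h_Q$, recalling that $\ell\le2/R$. There are three cases.
\begin{itemize}
\item If $k=0$, then $\int_{\Omega_Q}h_Q\,d\lambda\approx\ell^p\gtrsim R^2\ell^\gamma$.
\item If $k\ge1$ and $(p,k)\ne(1,1)$, then $c_0:=\gamma-\max\{p,2\}$ is positive. The points with $|x-x_Q|\approx1$ give $\int_{\Omega_Q}h_Q\,d\lambda\gtrsim\ell^{\max\{p,2\}}\gtrsim R^{c_0}\ell^\gamma$.
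\item If $p=k=1$, then $\gamma=2$ and $h_Q(z)=\ell^2/|x-x_Q|$ on $\Omega_Q$. So $\int_{\Omega_Q}h_Q\,d\lambda\gtrsim\ell^\gamma\log R$.
\end{itemize}
In all cases $\int_{\Omega_Q}h_Q\,a\,d\lambda\gtrsim(\log R)\,a(z_Q)\,\ell^\gamma$. Together with \eqref{e:e-lower} and \eqref{e:selected}, this proves \eqref{e:step4}.

\medskip
Combining \eqref{e:step1}, \eqref{e:step2}, \eqref{e:step3} and \eqref{e:step4}, we arrive at
\[
\int w\,d\sigma\ge\int w\,d\lambda+(c\log R-C)\,\Xi-C\calE ,
\]
where $c,C>0$ do not depend on $R$. We take $R$ so large that $c\log R-C\ge2$. Since $a\ge w/2$, and $w(z_Q)=0$ for $Q\in\calR\setminus\calR_0$, the proposition follows on undoing the dilation.
\end{proof}

\subsection{Proof of the Main Lemma}

We sum Proposition~\ref{p:key} over $j$, using the bounded overlap of the balls $B_j$, the bound $\sum_j\rho_j^m\lesssim1$, \eqref{e:top} and \eqref{e:heavy}. This gives
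\[
\int_U\varphi^L\,d\sigma\ge\int_U\varphi^L\,d\lambda+\sum_{Q\in\calR}|Q|\sum_jw_j(z_Q)\Big(\frac{\ell(Q)}{r_j}\Big)^\gamma-CR^{-L/2}-o(1).
\]
Since $B'(0,1)\setminus U\subset G$, Lemma~\ref{l:graph} gives $\int_{\V\setminus U}\varphi^L\,d\sigma\ge\int_{\V\setminus U}\varphi^L\,d\lambda-o(1)$. On the other hand, $\int\varphi^L\,d\sigma=\int\varphi^L\,d\lambda+o(1)$, because $\mu_i\to\lambda$. Hence
\begin{equation}\label{e:packing}
\sum_{Q\in\calR}|Q|\sum_jw_j(z_Q)\Big(\frac{\ell(Q)}{r_j}\Big)^\gamma\lesssim R^{-L/2}+o(1).
\end{equation}

Call a cube $Q\in\calS$ \emph{dominant} if $\rho(z_Q)\le3R^2\ell(Q)$. If $Q$ is dominant and $w_j(z_Q)\ne0$, then $r_j\approx R\,\ell(Q)$. If moreover $Q\subset B'(0,1/2)$, then $\sum_jw_j(z_Q)=1$. So \eqref{e:packing} and \eqref{e:heavy} imply that
\begin{equation}\label{e:dominant}
\sum_{\substack{Q\in\calS\text{ dominant}\\ Q\subset B'(0,1/2)}}|Q|\lesssim R^{\gamma-L/2}+o(1).
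\end{equation}

The set $U$ is the union of the sets $U_Q:=\{z\in\V:\dist(z,Q)<R^2\ell(Q)\}$, $Q\in\calS$. If $Q$ is not dominant, there is $P\in\calS$ with $R^2\ell(P)-\dist(z_Q,P)>3R^2\ell(Q)$. Then $U_Q\subset U_P$ and $\ell(P)>3\ell(Q)$. As the side lengths are bounded, $U$ is already the union of the sets $U_Q$ with $Q$ dominant. We have $\lambda(U_Q)\lesssim R^{2m}|Q|$, and $Q\subset B'(0,1/2)$ whenever $U_Q$ meets $B'(0,1/4)$. By \eqref{e:dominant} and the choice of $L$,
\[
\lambda\big(U\cap B'(0,1/4)\big)\lesssim R^{2m+\gamma-L/2}+o(1)\le R^{-1}+o(1).
\]
Finally, Lemma~\ref{l:graph} gives
\[
\mu(\Gamma)=\sigma(G)\ge(1-\ve)\,\lambda\big(B'(0,1/4)\setminus U\big)-\ve\ge4^{-m}-CR^{-1}-o(1).
\]
This is at least $\frac12\,4^{-m}$ if we first take $R$ large and then $i$ large. Since $\Gamma$ is an $\eta$-Lipschitz graph and $\eta\le\delta$, Theorem~\ref{thm:mainlemma} is proved. \qed

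\section{The proof that density implies rectifiability}\label{sec:proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:local}}]
Suppose that the theorem fails for some $s$ and $\delta$, and let $(\mu_i,E_i)$ be a counterexample with $\ve=c=1/i$. Put $h_i:=i^{-1/(2s)}$, and replace $\mu_i$ by $(\mu_i)_{0,h_i}$ and $E_i$ by $D_{1/h_i}E_i$. Then $0\in E_i$, and
\[
\mu_i\big(B(0,1/h_i)\setminus E_i\big)\le i^{-1/2},\qquad
|\mu_i(B(X,r))-r^s|\le r^s/i\quad\text{for $X\in E_i$ and $r\le1/h_i$.}
\]
By Lemma~\ref{l:limits}, a subsequence converges to some $\nu_0\in\calU^s$. Proposition~\ref{p:flat} shows that $s$ is an integer. Since the pairs are counterexamples, every Borel $\delta$-Lipschitz $s$-graph in $E_i$ must then have $\mu_i$-measure less than $i^{-1/2}$.

Let $Y_l$, $r_l$ and $\V$ be as in Proposition~\ref{p:flat}. For each $l$ we have $(\mu_i)_{Y_l,r_l}\to(\nu_0)_{Y_l,r_l}$ as $i\to\infty$. So, if $i=i(l)$ tends to infinity fast enough, the measures $(\mu_i)_{Y_l,r_l}$ and the sets $D_{1/r_l}(E_i-Y_l)\cap B(0,10)$ satisfy the hypotheses of Theorem~\ref{thm:mainlemma}, and also $r_l^{-s}i^{-1/2}\to0$. That theorem provides, for large $l$, a $\delta$-Lipschitz $s$-graph in $E_i$ of $\mu_i$-measure at least $\frac12\,4^{-s}r_l^s$. This is a contradiction.
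\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:ratio}}]
Let $\ve$ be as in Theorem~\ref{thm:local}, and set $\omega:=1+\ve$. For $\mu$-a.e. $X$ there are rational numbers $\theta,r_0>0$ such that
\begin{equation}\label{e:theta}
|\theta^{-1}\mu(B(X,r))-r^s|\le\ve r^s\qquad\text{for all }0<r\le r_0 .
\end{equation}
So every Borel set $A$ with $\mu(A)>0$ contains a compact set $F$ of positive measure on which \eqref{e:theta} holds with fixed $\theta$ and $r_0$. Let $X\in F$ be a density point of $F$. For small $r$, the measure $\theta^{-1}\mu_{X,r}$ and the set $D_{1/r}(F-X)\cap B(0,1)$ satisfy the hypotheses of Theorem~\ref{thm:local}. Hence $s$ is an integer, and $A$ meets a $\delta$-Lipschitz $s$-graph in a set of positive measure.

Now choose a countable union of closed $\delta$-Lipschitz $s$-graphs that has maximal measure with respect to some finite measure equivalent to $\mu$. By what we have just shown, its complement is $\mu$-null.
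\end{proof}

If \eqref{e:density} holds, then Corollary~\ref{cor:ratio} applies for every $\delta>0$. Also $\mu\ll\calH^s$, because the upper density is finite $\mu$-a.e. \cite[2.10.19]{Fed69}. This proves the first implication of Theorem~\ref{thm:main}.

\section{The proof that rectifiability implies density}\label{sec:converse}

Let $\mu$ be $m$-rectifiable, and let $\Gamma$ be a closed $\delta$-Lipschitz $m$-graph over a plane $\V$. The restriction of $\pi$ to $\Gamma$ is bi-Lipschitz, and $\mu\ll\calH^m$. So $\pi_\#(\mu\lfloor\Gamma)=f\lambda$ for a locally integrable function $f$, and $0<f(X')<\infty$ for $\mu$-a.e. $X\in\Gamma$. For $X\in\Gamma$ and $r>0$,
\[
\Gamma\cap\pi^{-1}\big(B'(X',r/(1+\delta))\big)\ \subset\ \Gamma\cap B(X,r)\ \subset\ \Gamma\cap\pi^{-1}\big(B'(X',r)\big).
\]
The restriction of $\mu$ to the complement of $\Gamma$ has zero $m$-density at $\calH^m$-a.e. point of $\Gamma$ \cite[2.10.19]{Fed69}. Lebesgue's differentiation theorem on $\V$ therefore gives
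\[
(1+\delta)^{-m}f(X')\le\Theta^m_*(\mu,X)\le\Theta^{m,*}(\mu,X)\le f(X')\qquad\text{for $\mu$-a.e. }X\in\Gamma .
\]
Countably many such graphs carry $\mu$. Hence $0<\Theta^{m,*}(\mu,\cdot)\le(1+\delta)^m\,\Theta^m_*(\mu,\cdot)<\infty$ $\mu$-a.e. Letting $\delta\to0$ along a sequence, we obtain \eqref{e:density}. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
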